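\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ep}{\varepsilon}
\newcommand{\G}{\mathcal G}

\title{The size of percolation clusters in preferential attachment graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\leftskip=2cm \rightskip=2cm \small
\noindent{\bfseries Summary.} We consider bond percolation on preferential and uniform attachment graphs, together with growing random graphs with independent edges. Let $\rho_k$ be the limiting proportion of vertices in clusters of exactly $k$ vertices. We determine the asymptotic behaviour of $\rho_k$ in every phase. It is a power of $k$ below the percolation threshold, an explicit multiple of $1/(k\log k)^2$ at the threshold, and a multiple of $k^{-3/2}\e^{-\zeta k}$ above it. This is the picture predicted for growing networks by Dorogovtsev, Mendes and Samukhin and by Krapivsky and Derrida. We also obtain asymptotics that are uniform near the threshold, where the cutoff is described by Landau's stable density. The proofs express the generating function of $(\rho_k)$ through a separatrix of a planar vector field, which is continued to complex time near a node.\par}

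\section{Introduction}

Fix an integer $m\ge2$ and $\delta\in(-m,\infty]$. The \emph{preferential attachment graph} starts from two vertices joined by $m$ edges. Each new vertex sends $m$ edges, one after the other, to earlier vertices, and each edge picks its endpoint with probability proportional to the current degree plus $\delta$. The case $\delta=0$ is the Barab\'asi--Albert model, and $\delta=\infty$ means that the endpoint is uniform. We keep each edge independently with probability $p\in(0,1)$ and call the resulting components \emph{clusters}.

We also treat the components of the \emph{$\gamma$-growing graph}, where $\gamma\in[0,1)$. Here two vertices $i<j$ are joined independently with probability $\min(1,\beta i^{-\gamma}j^{\gamma-1})$, for some $\beta>0$. The case $\gamma=0$ is Dubins' model. To handle both families at once, set
\[
(\alpha,\eta,c)=\Big(\frac1m,\ \frac m{m+\delta},\ mp\Big)\qquad\text{or}\qquad(\alpha,\eta,c)=\Big(0,\ \frac\gamma{1-\gamma},\ \frac\beta{1-\gamma}\Big),
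\]
respectively. We keep $\alpha$ and $\eta$ fixed and vary $c$, the mean number of retained edges per vertex.

As the graph grows, the proportion of vertices in clusters of size $k$ converges in probability to a constant $\rho_k$. The remaining mass $\theta=1-\sum_k\rho_k$ is the density of the giant component. It is positive exactly when
\[
c>c_*=\frac{\max(1-\eta,0)}{2+2\sqrt{(1-\alpha)(1+\alpha\eta)}},
\]
see \cite{BJR05,BR05,HHR,JMM} and the references there.

Callaway et al.\ \cite{CHKNS} observed that the transition in a growing network is of infinite order. This has since been proved for several models \cite{BJR05,BR05,Rio,EMO}. In 2001, Dorogovtsev, Mendes and Samukhin \cite{DMS} described the finite clusters in a closely related preferential attachment model, by a formal analysis of rate equations. They found a power law throughout the subcritical phase, the law $1/(k\log k)^2$ at the threshold, and an exponential cutoff at $k\asymp1/\theta$ just above it. The corresponding predictions for uniform attachment are in \cite{KKKR,CB} and in the paper of Krapivsky and Derrida \cite{KD}.

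The closest rigorous result that we know of is due to Jorritsma, Maillard and M\"orters \cite{JMM}. They show that in the critical $\gamma$-growing graph the tail $\sum_{j\ge k}\rho_j$ lies between two constant multiples of $1/(k(\log k)^2)$, and they expect similar critical behaviour for degree-based attachment. Largest subcritical clusters are studied in \cite{MS,BBHR}. Exact tails for killed branching random walks were obtained in \cite{AHZ}, under assumptions which exclude the present models.

We determine the individual probabilities $\rho_k$. Define $\omega$ by
\[
\omega^2=\frac{4c^2(1-\alpha)(1+\alpha\eta)-(1-\eta-2c)^2}{(1+\eta)^2}.
\]
If $\eta<1$, then $\omega^2$ vanishes at $c_*$, and we take $\omega>0$ for $c$ slightly larger than $c_*$. For $c<c_*$ we have $\omega=i\nu$ with $\nu\in(0,1)$. Put
\[
d=\frac{1+\nu}{1-\nu},\qquad A=\frac{8(1-\alpha c_*)^2}{(1-\alpha)(1+\eta)^2}.
\]

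\begin{theorem}\label{th1}
Fix $c>0$. As $k\to\infty$, the following holds.
\begin{itemize}
\item[(i)] If $c<c_*$, then $\rho_k\sim Ck^{-1-d}$ for some $C>0$.
\item[(ii)] If $c=c_*$, then $\displaystyle\rho_k\sim\frac A{k^2(\log k)^2}$.
\item[(iii)] If $c>c_*$, then $\rho_k\sim Ck^{-3/2}\e^{-\zeta k}$ for some $C>0$ and $\zeta=\zeta(c)>0$.
\end{itemize}
\end{theorem}

The next theorem shows how the three laws turn into one another. Let
\[
\varphi(y)=\frac1\pi\int_0^\infty\e^{-t\log t-yt}\sin(\pi t)\dd t,\qquad y\in\mathbb R,
\]
be Landau's density. It is the density of a totally skewed $1$-stable law, and it is continuous and positive on $\mathbb R$ \cite{Zol}.

\begin{theorem}\label{th2}
Assume $\eta<1$, that is, $\delta>0$ or $\gamma<1/2$. Let $c\to c_*$ and $k\to\infty$ simultaneously.
\begin{itemize}
\item[(i)] If $c<c_*$, then $\displaystyle\rho_k\sim A\Big(\frac{d-1}{1-k^{1-d}}\Big)^2k^{-1-d}$.
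\item[(ii)] If $c>c_*$ and $k\zeta\to0$, then $\displaystyle\rho_k\sim\frac{A\,\omega^2}{k^2\sin^2(\omega\log k)}$.
\item[(iii)] If $c>c_*$ and $k\zeta$ stays away from $0$, then $\displaystyle\rho_k\sim\frac A{k^2}\,\varphi\big(-1-\log(k\zeta)\big)$.
\end{itemize}
Moreover, there is a constant $B>0$ such that $\zeta\sim\theta/(\e A)\sim B\e^{-\pi/\omega}$ as $c\downarrow c_*$.
\end{theorem}

\begin{remark}
For $\eta=0$ we have $A=2/(1-2c_*)^2$ and $\omega^2=4c(1-\alpha c)-1$. Theorem \ref{th1} then proves formulae (4), (6) and (37) of \cite{KD} for binomial and Poisson out-degrees. For the critical $\gamma$-growing graph, summation turns the bounds of \cite{JMM} into the equivalent $8(1-\gamma)^2/(k(\log k)^2)$.
\end{remark}

\begin{remark}
Several limiting cases of Theorem \ref{th2}, including the relation between $\zeta$ and $\theta$, have heuristic counterparts in \cite{DMS}. The function $\sin(\omega T)/\omega$ also governs the largest component in the critical window \cite{JMM}. If $\eta\ge1$, then $c_*=0$ and Theorem \ref{th1}(iii) applies for every $c$. We do not study the limit $c\downarrow0$ in that case.
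\end{remark}

\begin{remark}
For Theorem \ref{th1}(i) we use a technique that Maillard \cite{Mai} applied to branching Brownian motion with absorption. A normal form at a node gives the singular expansion of a generating function, a probabilistic bound shows that the singular term is present, and a transfer theorem gives the coefficients. In our setting the vector field itself depends on the variable of the generating function, so that the normal form is needed with parameters.
\end{remark}

Section \ref{sec2} derives a planar differential system from the local limit of the graph and proves a moment estimate. Section \ref{sec3} studies the solutions of this system that escape to infinity. Section \ref{sec4} states the results from complex analysis that we use. Parts (i) and (iii) of Theorem \ref{th1} are proved in Section \ref{sec5}. Part (ii) and Theorem \ref{th2} are proved in Section \ref{sec6}. The letter $\ep$ denotes small positive constants, which may change from line to line.

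\section{The local limit and its generating functions}\label{sec2}

Throughout, $q=1-\alpha c>0$ and $\lambda=(1+\eta)/2$. Expressions such as $(1-\alpha u)^{1/\alpha}$ are read as limits when $\alpha=0$ or $\eta=0$.

\subsection{A branching process}

Consider individuals with a position $t\ge0$ and a type $\varnothing$, $O$ or $Y$. The root has type $\varnothing$, and its position is exponential with rate $2\lambda$. An individual at $t$ has two independent families of children.
\begin{itemize}
\item[$-$] Children of type $O$ are placed at $t$ plus independent standard exponential variables. If $\alpha=0$, their number is Poisson with mean $c$. Otherwise it is $\mathrm{Bin}(m-1,p)$ for a parent of type $Y$, and $\mathrm{Bin}(m,p)$ for the other types.
\item[$-$] Children of type $Y$ form a Poisson process on $[0,t]$ with random intensity $\Gamma c\,\e^{\eta(t-y)}\dd y$. Here $\Gamma$ is a Gamma variable with scale $\alpha\eta$. Its mean is $1+\alpha\eta$ for a parent of type $O$, and $1$ for the other types. If $\alpha\eta=0$, then $\Gamma=1$.
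\end{itemize}
Let $N$ be the total number of individuals.

\begin{fact}
For every $k$, we have $\rho_k=P(N=k)$.
\end{fact}

For finite $\delta$ this follows from local convergence to the P\'olya point tree (\cite{BBCS} and \cite{GHHR}, Theorem 1.5), after thinning the edges. For $\delta=\infty$ see \cite{Rio,BBHR}, and for the $\gamma$-growing graph see \cite{BJR07}, Theorem 9.1. In our coordinates, vertex $i$ out of $n$ has position $(1+\eta)^{-1}\log(n/i)$. The types $O$ and $Y$ mark vertices that are older and younger than their parent.

\subsection{The differential system}

Write $P_{t,j}$ for the law of the process started from one individual of type $j$ at $t$. Set
\[
G(s)=\sum_{k\ge1}\rho_ks^k,\qquad g_j(t;s)=\sum_{k\ge1}P_{t,j}(N=k)s^k .
\]
Let $R$ be the supremum of all $s\ge1$ such that $g_O(t;s)\le1$ and $g_Y(t;s)\le1$ for every $t$. It is finite because $P_{0,Y}(N=1)>0$, and it is attained by monotone convergence. For complex $|s|\le R$ define $X_s=(u,v)$ by
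\begin{equation}\label{uv}
u(t)=c\int_t^\infty\e^{t-y}(1-g_O(y;s))\dd y,\qquad v(t)=c\int_0^t\e^{\eta(t-y)}(1-g_Y(y;s))\dd y .
\end{equation}
Then $|u-c|\le c$, $v(0)=0$, $\Re v$ is non-decreasing, and $X_s(t)$ is continuous in $s$. Put
\[
L(v)=(1+\alpha\eta v)^{-1/(\alpha\eta)},\qquad H(u,v)=s(1-\alpha u)^{1/\alpha}L(v).
\]
Conditioning on the first generation gives $g_\varnothing=H$ and
\begin{equation}\label{g}
g_O=-\partial_vH=\frac H{1+\alpha\eta v},\qquad g_Y=-\partial_uH=s(1-\alpha u)^{1/\alpha-1}L(v).
\end{equation}
From now on $g_O$ and $g_Y$ also denote the functions of $(u,v,s)$ given by \eqref{g}. Thus $X_s$ solves the autonomous system
\begin{equation}\label{sys}
u'=u-c(1-g_O),\qquad v'=\eta v+c(1-g_Y),
\end{equation}
whose right-hand side we call $F=(F_u,F_v)$. Averaging over the position of the root,
\begin{equation}\label{Gint}
G(s)=2\lambda\int_0^\infty\e^{-2\lambda t}H(X_s(t))\dd t .
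\end{equation}
A direct computation shows that along any solution of \eqref{sys},
\begin{equation}\label{Hprime}
H'=-(u'g_Y+v'g_O)=-q(ug_Y+\eta vg_O).
\end{equation}

If $\theta=0$, then \eqref{Gint} gives $X_1\equiv0$, and hence $R=1$. We call $s$ \emph{admissible} if $|s|\le R$, except that $s=1$ is not admissible when $\theta=0$.

\begin{lemma}\label{escape}
For $s\in(0,R]$ we have $g_O\le g_Y$, and $g_Y$ is non-increasing in $t$. For admissible $s$ we have $\Re v(t)\to\infty$. This convergence is uniform for $c$ in a compact interval and $s$ in a compact subset of the unit circle not containing $1$.
\end{lemma}

\begin{proof}
Let $s\in(0,R]$. Then $0\le u\le c$ and $g_O\le(1-\alpha u)g_Y\le1-\alpha u$, so that $u'\le qu$. With \eqref{Hprime},
\begin{equation}\label{mono}
(\log g_Y)'=\frac{H'}H+\frac{\alpha u'}{1-\alpha u}\le-\frac{(1-\alpha)qu}{1-\alpha u}\le0 .
\end{equation}
For $|s|\le R$, a termwise comparison with $g_Y(t;R)\le1$ gives
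\begin{equation}\label{aper}
1-\Re g_Y(t;s)\ge P_{t,Y}(N=1)\,(R-\Re s).
\end{equation}
If $|s|\le1$ and $s\ne1$, this bounds $\Re v(1)$ away from $0$. Also $|g_Y|\le L(\Re v)$, whence $\Re v'\ge c(1-L(\Re v))$. This proves the divergence for such $s$, with the stated uniformity.

Now let $\theta>0$. If $g_Y(\cdot;R)$ were identically $1$, then \eqref{uv} and \eqref{mono} would give $X_R\equiv0$, hence $R=1$ and $\theta=0$. By monotonicity, $v(t;R)\to\infty$. Finally, $\Re v(t;s)\ge v(t;R)$ for $|s|\le R$.
\end{proof}

\subsection{Comparison with the linearised system}

Write $s=\e^{-h}$. To first order in $(u,v,h)$, the system \eqref{sys} reads
\begin{equation}\label{lin}
X'=MX+ch\binom{-1}{1},\qquad M=\begin{pmatrix}1-c&-c(1+\alpha\eta)\\c(1-\alpha)&\eta+c\end{pmatrix}.
\end{equation}
The eigenvalues of $M$ are $\lambda(1\pm i\omega)$. If $\eta<1$, then $\det M=q(\eta(1+\alpha c)+c(1-\eta))>0$. In that case \eqref{sys} has, for small $h$, an equilibrium
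\begin{equation}\label{equil}
e(h)=\kappa h\,(\eta,-1)+O(h^2),\qquad\kappa=cq/\det M .
\end{equation}

Along solutions of $X'=MX$, the slope $z=v/u$ satisfies $z'=Q(z)$, where
\[
Q(z)=c(1+\alpha\eta)z^2-(1-\eta-2c)z+c(1-\alpha).
\]
If $c>c_*$, then $Q>0$ on $[0,\infty)$. If $c\le c_*$, then $Q$ has roots $0<\sigma_+\le\sigma_-$. The vectors $(1,\sigma_\pm)$ are then eigenvectors of $M$, with eigenvalues
\begin{equation}\label{eig}
\lambda_\pm=1-c-c(1+\alpha\eta)\sigma_\pm=\eta+c+c(1-\alpha)/\sigma_\pm .
\end{equation}
We have $\lambda_+/\lambda_-=d$ for $c<c_*$, and $\lambda_\pm=\lambda$ for $c=c_*$.

For $s=1$, $0\le u\le c$ and $v\ge0$, convexity and the inequality $1-xy\le(1-x)+(1-y)$ on $[0,1]^2$ give
\begin{equation}\label{kpp}
F_u(X)\ge(MX)_u,\qquad F_v(X)\le(MX)_v .
\end{equation}
Solutions of \eqref{sys} in this region with $u>0$ therefore satisfy $z'\le Q(z)$. These comparisons give a short proof of the known value of the threshold, which covers all our models.

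\begin{lemma}\label{threshold}
We have $\theta>0$ if and only if $c>c_*$.
\end{lemma}

\begin{proof}
Suppose that $\theta>0$. Along $X_1$ we have $v\to\infty$, hence $g_O\to0$ and $0<u\le c$. So $z$ goes from $0$ to $\infty$ while $z'\le Q(z)$. Then $Q$ has no positive root, and $c>c_*$.

Suppose that $\theta=0$, and let $h\downarrow0$. Along a subsequence, $X_s/(h+u(0))$ converges locally uniformly to a non-negative solution $(U,V)$ of \eqref{lin}. Here $h$ is replaced by some $h_0\in[0,1]$, and the initial value is $(1-h_0,0)$. If $U$ vanished at some time, then $U'\ge0$ at that time would force $V=h_0=0$. The solution would then be identically zero, which is false. So $z=V/U$ is finite on $[0,\infty)$ and satisfies $z'\ge Q(z)$. This is impossible for $c>c_*$.
\end{proof}

Let $N^*$ be the total progeny of an individual of type $O$ at a standard exponential position. The following estimate will show that the constant in Theorem \ref{th1}(i) does not vanish.

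\begin{proposition}\label{moments}
If $c<c_*$ and $r>d$, then $E[(N^*)^r]=\infty$.
\end{proposition}

\begin{proof}
Let $r\ge1$ be such that $E[(N^*)^r]<\infty$. Put $w_j(t)=E_{t,j}[N^r]$, and define $U,V$ by \eqref{uv} with $w_j$ in place of $1-g_j$. Since $x\mapsto x^r$ is superadditive,
\[
w_O\ge U+(1+\alpha\eta)V,\qquad w_Y\ge(1-\alpha)U+V .
\]
By assumption $U(0)<\infty$. Hence $U$ is finite everywhere, $w_O$ is finite almost everywhere, and the increasing function $V$ is finite everywhere. Almost everywhere,
\[
U'\le(1-c)U-c(1+\alpha\eta)V,\qquad V'\ge c(1-\alpha)U+(\eta+c)V .
\]
Thus $z=V/U$ satisfies $z'\ge Q(z)$, which gives $\liminf_{t\to\infty}z\ge\sigma_+$. As $z$ does not explode, we also have $z\le\sigma_-$. By \eqref{eig}, it follows that $U'\le(\lambda_++o(1))U$ and $V'\ge\lambda_-V$. Hence, for large $t$,
\[
U(t)\le\e^{(\lambda_++o(1))t},\qquad w_O(t)\ge V(t)\ge\ep\e^{\lambda_-t}.
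\]
Apply the second bound with exponent $1$ and use Jensen's inequality. For the exponent $r$ we get $w_O(t)\ge\ep\e^{r\lambda_-t}$, and so $U(t)\ge\ep\e^{r\lambda_-t}$. The first bound now gives $r\le d$.
\end{proof}

\section{Solutions that escape to infinity}\label{sec3}

We first construct the curve along which solutions leave to infinity with $u$ bounded. The proof is a contraction argument, given in the Appendix.

\begin{lemma}\label{stable}
Let $s$ range over a bounded disc and $c$ over a compact interval. There is $V_*>0$ with the following properties.

On $\mathcal B=\{|u|\le2c,\ \Re v>V_*\}$ we have $|g_O|,|g_Y|\le1/2$. For $\Re V>V_*$, exactly one solution of \eqref{sys} has $v(0)=V$ and stays in $\mathcal B$ for all $t\ge0$. It is holomorphic in $(V,s)$ and continuous in $(V,s,c)$. If $V$ and $s$ are positive, then it is real and $0<u<c$.
\end{lemma}

Write $u(0)=\Psi(V,s)$ for this solution. By uniqueness, $u(t)=\Psi(v(t),s)$ for all $t\ge0$. Hence $F_u=F_v\,\partial_V\Psi$ on the graph of $\Psi$. Note that $\Re F_v\ge c/2$ there.

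\begin{lemma}\label{family}
Let $s_0$ be admissible. There are $\ep,t_1>0$ and solutions $X(t;\tau,s)$, $t\ge0$, of \eqref{sys}, holomorphic in $|\tau|<\ep$, $|s-s_0|<\ep$, such that:
\begin{itemize}
\item[(a)] $\partial_\tau X=\partial_tX$, and $X\in\mathcal B$ for $t\ge t_1$. The functions $u$, $g_O$, $g_Y$ and $v(0)$ are bounded.
\item[(b)] For admissible $s$ near $s_0$, we have $X_s=X(\cdot;\tau(s),s)$, where $\tau(s)$ is continuous and $\tau(s_0)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{escape}, we can choose $t_1$ such that $V_0=v(t_1;s_0)$ has real part at least $V_*+1$. Let $V(\tau,s)$ solve $\partial_\tau V=F_v(\Psi(V,s),V)$ with $V(0,s)=V_0$. Let $X(\cdot;\tau,s)$ be the solution that passes through $(\Psi(V,s),V)$ at time $t_1$. For small $\ep$ it exists on $[0,t_1]$ and is close to $X_{s_0}$ there. Afterwards it stays in $\mathcal B$.

The vectors $\partial_\tau X$ and $\partial_tX$ solve the same linear equation and agree at $t_1$. This proves (a). For admissible $s$ near $s_0$, the solution $X_s$ stays in $\mathcal B$ after $t_1$, so it lies on the graph of $\Psi$. Since $v(t_1;s)$ is continuous in $s$ and $\partial_\tau V\ne0$, we obtain (b).
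\end{proof}

For any solution $X$ along which $H$ is bounded, put
\[
\G=2\lambda\int_0^\infty\e^{-2\lambda t}H(X(t))\dd t .
\]
For the family of Lemma \ref{family}, the function $\G(\tau,s)$ is holomorphic, and $G(s)=\G(\tau(s),s)$. Integration by parts gives
\begin{equation}\label{Gode}
\partial_\tau\G=2\lambda\big(\G-H|_{t=0}\big).
\end{equation}

\begin{corollary}\label{regular}
Let $s_0$ be admissible with $g_Y(0;s_0)\ne1$. This holds whenever $|s_0|\le R$ and $s_0\ne R$. Then $G$, $u(0;\cdot)$ and all the $g_j(t;\cdot)$ extend holomorphically to a common disc around $s_0$.

Let $c$ range over a compact interval and $s_0$ over a compact subset of the unit circle not containing $1$. Then the radius of the disc, and a bound for $G$ on it, can be chosen uniformly.
\end{corollary}

\begin{proof}
The sufficient condition follows from \eqref{aper}. The function $\tau(s)$ solves $v(0;\tau,s)=0$, and $\partial_\tau v(0;0,s_0)=c(1-g_Y(0;s_0))\ne0$. By the implicit function theorem, $\tau(s)$ extends holomorphically, which gives the required extensions.

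In the uniform setting, a single $t_1$ works by Lemma \ref{escape}. The paths $X_{s_0}([0,t_1])$ lie in a fixed compact subset of the domain of $F$. Hence $\ep$ and the bounds in Lemma \ref{family} are uniform. Moreover, $|\partial_\tau v(0;0,s_0)|$ is bounded below by \eqref{aper}. So the implicit function is defined on a disc of uniform radius.
\end{proof}

The divergence of $F$ is the constant $2\lambda$, by \eqref{g}. This allows us to compute $\G$ from data at time $0$.

\begin{lemma}\label{wronski}
Let $X(t;h)$, $t\ge0$, be solutions of \eqref{sys} with $s=\e^{-h}$, holomorphic in $h$ on a disc. Assume that $u$, $g_O$, $g_Y$ and $v(0)$ are bounded. Then, at $t=0$,
\[
u'\partial_hv-v'\partial_hu=c(\G-H).
\]
\end{lemma}

\begin{proof}
Let $W(t)=\det(X',\partial_hX)$. Since $\partial_hF=c(-g_O,g_Y)$, the variational equation gives
\[
W'=2\lambda W+c(u'g_Y+v'g_O)=2\lambda W-cH'.
\]
We have $v=O((1+t)\e^{\eta t})$, so Cauchy's estimates show that $\e^{-2\lambda t}W\to0$. Therefore $W(0)=c\int_0^\infty\e^{-2\lambda t}H'\dd t$. Integrating by parts gives the claim.
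\end{proof}

Let $a(h)=u(0;\e^{-h})$. Applied to $X_s$, for which $v(0)=0$, the lemma yields
\begin{equation}\label{Ga}
G(\e^{-h})=\e^{-h}(1-\alpha a)^{1/\alpha}-\big(1-\e^{-h}(1-\alpha a)^{1/\alpha-1}\big)\partial_ha,\qquad\Re h>0 .
\end{equation}

It remains to prepare the study of $s=1$ when $c\le c_*$. Let $Z(t;h)$ be the solution from Lemma \ref{stable} with $V=V_*+1$ and $s=\e^{-h}$, continued to negative times. For real $h>0$, the second coordinate of $X_s$ increases from $0$ to $\infty$. Hence
\begin{equation}\label{shift}
X_s(t)=Z(t+\tau_h;h),
\end{equation}
where $\tau_h<0$ is the largest zero of the second coordinate of $Z(\cdot;h)$.

\begin{lemma}\label{separatrix}
Let $c\le c_*$. Then $Z(t;0)=(u,v)$ is defined for all real $t$, has positive coordinates, and tends to $0$ as $t\to-\infty$. Moreover, $v-\sigma_+u\ge\ep\e^{\lambda_-t}$ for $t\le0$.
\end{lemma}

\begin{proof}
Let $(t_-,\infty)$ be the maximal interval on which $0<u<c$ and $v>0$. On it, $v'\ge c(1-L(v))>0$ and $z'\le Q(z)$. Since $z\to\infty$ as $t\to\infty$, we have $z>\sigma_-$ throughout.

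Suppose that $t_-$ is finite. The solution is bounded as $t\downarrow t_-$, so it extends to $t_-$. There we cannot have $u=c$, since $u'>0$ at such a point. We cannot have $u=0<v$, since $u'<0$ at such a point. Finally, $v=0$ would imply $u=0$, and the origin is an equilibrium. So $t_-=-\infty$.

The lower bound on $v'$ now forces $v\to0$ as $t\to-\infty$, and then $u<v/\sigma_-\to0$. The vector $(-\sigma_+,1)$ is a left eigenvector of $M$ for $\lambda_-$. By \eqref{kpp}, the positive function $\e^{-\lambda_-t}(v-\sigma_+u)$ is therefore non-increasing.
\end{proof}

\section{Preliminaries from complex analysis}\label{sec4}

We need the Poincar\'e--Dulac theorem with parameters (\cite{Bru}; see also \cite{Arn}, \S36), in dimension two.

\begin{fact}\label{PD}
Consider a holomorphic vector field near $0\in\mathbb C^2$ that vanishes at $0$ and depends holomorphically on a parameter $\mu$ near $0\in\mathbb C^n$. Let $M(\mu)$ be its Jacobian at $0$. Suppose that $M(0)$ has real eigenvalues $0<\lambda_-\le\lambda_+$. Then there is a change of variables $X=\Phi(\xi,\mu)=\xi+O(|\xi|^2)$, holomorphic near $(0,0)$, with the following effect.
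\begin{itemize}
\item[$-$] If $\lambda_+/\lambda_-\notin\{2,3,\dots\}$, the system becomes $\xi'=M(\mu)\xi$. This includes the case of a Jordan block.
\item[$-$] If $\lambda_+/\lambda_-=d\in\{2,3,\dots\}$, it becomes $\xi_-'=\lambda_-(\mu)\xi_-$, $\xi_+'=\lambda_+(\mu)\xi_++r(\mu)\xi_-^d$ in an eigenbasis of $M(\mu)$, with $r$ holomorphic.
\end{itemize}
\end{fact}

For $r>0$, let $\psi_r(h)=h^r$ if $r\notin\mathbb N$, and $\psi_r(h)=h^r\log h$ if $r\in\mathbb N$. The next statement is the transfer theorem of Flajolet and Odlyzko (\cite{FO}; \cite{FS}, Sections VI.2 and VI.3), written in the variable $h=-\log s$.

\begin{fact}\label{transfer}
Let $f(s)=\sum f_ks^k$ be holomorphic in the unit disc and at every point of the unit circle other than $1$. Suppose that $f(\e^{-h})$ extends holomorphically to small $h$ with $|\arg h|<3\pi/4$, and that there
\[
f(\e^{-h})=P(h)+K\psi_r(h)+O(|h|^{r+\ep}),
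\]
with $P$ holomorphic at $0$. Then $f_k=KC_rk^{-1-r}+O(k^{-1-r-\ep'})$ for some $\ep'>0$, where $C_r\ne0$ depends only on $r$.
\end{fact}

\section{Proof of Theorem \ref{th1} away from the threshold}\label{sec5}

By Corollary \ref{regular}, the only possible singularity of $G$ on the circle $|s|=R$ is the point $R$. Below the threshold, the initial point of $X_s$ runs into the node as $s\to R$. Above it, the trajectory becomes tangent to the line $v=0$.

\subsection{The subcritical phase}

Let $c<c_*$, so that $\theta=0$ and $R=1$.

\begin{lemma}\label{aexp}
The function $a$ extends holomorphically to small $h$ with $|\arg h|<4\pi/5$. There,
\[
a(h)=P(h)+K\psi_d(h)+O(|h|^{d+\ep}),
\]
where $P$ is holomorphic at $0$, $P(0)=0$ and $K\ne0$.
\end{lemma}

\begin{proof}
Apply Fact \ref{PD} at the equilibrium $e(h)$, with parameter $h$. Use an eigenbasis that equals $(1,\sigma_\pm)$ at $h=0$. By Lemma \ref{separatrix}, and since the equilibrium is repelling, there is $t_0$ such that $Z(t;h)=e(h)+\Phi(\xi(t;h),h)$ for all $t\le t_0$ and all small $h$.

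We have $\xi_-=y_0(h)\e^{\lambda_-(h)t}$, with $y_0$ holomorphic. At $h=0$ this gives
\[
Z(t;0)=y_0(0)\e^{\lambda_-t}(1,\sigma_-)+o(\e^{\lambda_-t}),\qquad t\to-\infty .
\]
Hence $y_0(0)>0$ by Lemma \ref{separatrix}. Solving the equation for $\xi_+$ gives $\xi_+=\Xi(\xi_-,h)$, where
\[
\Xi(y,h)=r_1(h)y^{d(h)}+r_2(h)y^d\int_0^{\log y}\e^{(d(h)-d)x}\dd x,\qquad d(h)=\frac{\lambda_+(h)}{\lambda_-(h)} .
\]
The functions $r_1,r_2$ are holomorphic, and $r_2=0$ unless $d\in\mathbb N$. For $y\notin(-\infty,0]$ with $|y|\asymp|h|$,
\begin{equation}\label{Xi}
\Xi(y,h)=r_1(0)y^d+r_2(0)y^d\log y+O(|h|^{d+1/2}).
\end{equation}

By \eqref{equil}, $v=-\kappa h+\sigma_-\xi_-+\sigma_+\xi_+$ up to terms of second order. Near the origin, the set $\{v=0\}$ is therefore described by
\[
\xi_-=Y(h,\xi_+),\qquad u=U(h,\xi_+).
\]
Here $Y$ and $U$ are holomorphic and vanish at $0$, and $y_1=\partial_hY(0,0)=\kappa/\sigma_->0$. Consider the equation
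\begin{equation}\label{yeq}
y=Y(h,\Xi(y,h)).
\end{equation}
For $|\arg h|<4\pi/5$, the disc $|y-y_1h|\le|y_1h|/2$ avoids $(-\infty,0]$. For small $h$, Rouch\'e's theorem gives exactly one solution $y(h)$ in this disc. It is holomorphic in $h$, and $y(h)=y_1h(1+O(|h|^\ep))$ because $d>1$.

Now let $h\downarrow0$ through real values. Then $\tau_h\to-\infty$ in \eqref{shift}, since $v>0$ along $Z(\cdot;0)$. So $y=\xi_-(\tau_h;h)$ tends to $0$ and solves \eqref{yeq}. As $\Xi(y,h)=o(|y|)$, we get $y\sim y_1h$, and hence $y=y(h)$. Thus $a(h)=U(h,\Xi(y(h),h))$. This formula provides the extension, and \eqref{Xi} gives the expansion.

Finally, $a(h)=c(1-E[\e^{-hN^*}])$, and $N^*$ is finite almost surely. If $K$ were zero, Corollary \ref{regular} and Fact \ref{transfer} would give $P(N^*=k)=O(k^{-1-d-\ep})$. This contradicts Proposition \ref{moments}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}(i)]
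By Cauchy's estimates, the expansion of $a$ may be differentiated for $|\arg h|<3\pi/4$. The function $h\psi_d'-d\psi_d$ is a polynomial, and $a_1=P'(0)=cE[N^*]$ is positive. Inserting the expansion into \eqref{Ga} gives
\[
G(\e^{-h})=\widetilde P(h)-K(1+d)\big(1+(1-\alpha)a_1\big)\psi_d(h)+O(|h|^{d+\ep}),
\]
with $\widetilde P$ holomorphic at $0$. The coefficient of $\psi_d$ is not zero. Corollary \ref{regular} and Fact \ref{transfer} give the result, and the constant is positive because $\rho_k\ge0$.
\end{proof}

\subsection{The supercritical phase}

Let $c>c_*$. Then $\theta>0$, and $R$ is admissible.

\begin{lemma}\label{tangent}
We have $g_Y(0;R)=1$, $u(0;R)>0$ and $R>1$.
\end{lemma}

\begin{proof}
Suppose that $g_Y(0;R)<1$. By Lemma \ref{escape}, $g_O(t;R)\le g_Y(t;R)\le g_Y(0;R)$ for all $t$. By Corollary \ref{regular}, the functions $g_j(t;\cdot)$ extend to a common disc around $R$. Their coefficients are non-negative. By Pringsheim's theorem, the series therefore converge to these extensions on a common interval $[R,R+\ep)$.

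For $s$ close to $R$ the extensions are less than $1$. This holds on $[0,t_1]$ by continuity, and afterwards because $X\in\mathcal B$. It contradicts the definition of $R$.

Hence $1=g_Y(0;R)=R(1-\alpha u(0))^{1/\alpha-1}$. If $u(0)=0$, then $R=1$ and $X_1$ starts at the equilibrium $0$, so that $\theta=0$. Therefore $u(0)>0$ and $R>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}(iii)]
Take the family of Lemma \ref{family} at $s_0=R$. At $(t,\tau,s)=(0,0,R)$, Lemma \ref{tangent} and \eqref{sys} give
\[
v=v'=0,\qquad u'=qu>0,\qquad v''=\frac{c(1-\alpha)qu}{1-\alpha u}>0 .
\]
By \eqref{Hprime}, $H$ is non-increasing along $X_R$, and $H'(0)<0$. Hence $\G<H$ at this point. Equation \eqref{Gode} then gives $\partial_\tau\G\ne0$. Lemma \ref{wronski} gives $\partial_hv<0$, that is, $\partial_sv>0$.

Near $(0,R)$, the equation $v(0;\tau,s)=0$ is therefore equivalent to $R-s=\phi(\tau)^2$, with $\phi$ holomorphic, $\phi(0)=0$ and $\phi'(0)\ne0$. Since $\tau(s)$ is continuous, we can choose the sign of $\phi$ so that $\phi(\tau(s))=\sqrt{R-s}$ for real $s<R$ near $R$. Thus
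\[
G(s)=\G\big(\phi^{-1}(\sqrt{R-s}),s\big).
\]
This is a convergent power series in $\sqrt{R-s}$ whose linear coefficient is not zero. Corollary \ref{regular} and Fact \ref{transfer}, applied to $G(Rs)$ with $r=1/2$, give the claim with $\zeta=\log R$.
\end{proof}

\section{Proof of Theorem \ref{th2} and of the critical case}\label{sec6}

In this section $\eta<1$, and $c$ lies in a small neighbourhood of $c_*$. All implied constants are uniform in $c$. We parametrise both $h$ and $G(\e^{-h})$ by a complex time $T$ along the separatrix, and evaluate Cauchy's integral in the variable $T$. The map $T\mapsto h$ never has to be inverted.

Put $S(T)=\sin(\omega T)/\omega$, with $S(T)=T$ if $\omega=0$. Then $S'^2+\omega^2S^2=1$, and
\begin{equation}\label{add}
S(T+w)=S(T)S'(w)+S'(T)S(w),\qquad S'(T+w)=S'(T)S'(w)-\omega^2S(T)S(w).
\end{equation}

\subsection{A parametrisation of the generating function}

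\begin{proposition}\label{param}
There is $T_1$ such that the following holds for $c$ near $c_*$. There are holomorphic functions $h(T)$ and $J(T)$ on $\Sigma=\{\Re T>T_1,\ |\Im T|<4\}$, real for real $T$, with
\begin{equation}\label{hJ}
h(T)=b\,\e^{-T}S(T)+O(\e^{-\frac32\Re T}),\qquad J(T)=A_cb\,\e^{-T}S'(T)+O(\e^{-\frac32\Re T}).
\end{equation}
These estimates may be differentiated. For real $T\in(T_1,1/|\omega|)$ we have $h(T)>0$ and
\begin{equation}\label{GJ}
G(\e^{-h(T)})=1+jh(T)+J(T).
\end{equation}
The real numbers $b>0$, $A_c$ and $j$ depend continuously on $c$, and $A_{c_*}=A$.
\end{proposition}

\begin{proof}
\emph{Linearisation.} Apply Fact \ref{PD} at $e(h)$ with parameter $(h,c-c_*)$. We omit $c$ from the notation and write $M(h)$ for the Jacobian at $e(h)$. By Lemma \ref{separatrix} at $c_*$ and continuity, there is $t_0$ such that
\[
Z(t;h)=e(h)+\Phi(\xi(t;h),h),\qquad\xi(t;h)=\e^{(t-t_0)M(h)}\xi(t_0;h),\qquad t\le t_0 .
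\]
The matrix $M(h)$ is close to a fixed matrix with double eigenvalue $\lambda$. Hence $\xi=O(\e^{\frac34\lambda\Re t})$ for $\Re t\le t_0$ and $|\Im t|\le5/\lambda$. After decreasing $t_0$, the formula extends $Z$ holomorphically to this half-strip.

Let $\G(t;h)$ be the value of $\G$ for the solution $Z(t+\cdot;h)$. It solves $\G'=2\lambda(\G-H)$, so it also extends to the half-strip. Write $H(Z)=H_e+\ell\xi+O(|\xi|^2)$, where $H_e=1+O(h)$ and $\ell=-(1,1)+O(h)$ are holomorphic in $h$. The difference
\[
D=\G-H_e-2\lambda\ell(2\lambda-M(h))^{-1}\xi
\]
satisfies $D'=2\lambda D+O(|\xi|^2)$. Hence $D=O(\e^{\frac32\lambda\Re t})$. We have $(2\lambda-M)^{-1}=M/\det M$ and $(1,1)M=q(1,\eta)$. Therefore
\begin{equation}\label{Glin}
\G(t;h)=H_e-\frac{2\lambda q}{\det M}(\xi_u+\eta\xi_v)+O\big(|h||\xi|+\e^{\frac32\lambda\Re t}\big).
\end{equation}

\emph{The solution at $h=0$.} The vector $\xi(t;0)$ is real. Indeed, $Z(t;0)$ is real, so $\Im\xi$ is a solution of $X'=MX$ of size $O(\e^{3\lambda t/2})$ as $t\to-\infty$, and must vanish. We can thus write
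\[
\xi_v(t;0)=\e^{\lambda t}\big(B_1S(-\lambda t)+B_0S'(-\lambda t)\big),
\]
with $B_0,B_1$ real and continuous in $c$. At $c=c_*$ put $\sigma=\sigma_\pm$. The second row of $M$ and \eqref{eig} give
\[
\lambda B_1\e^{\lambda t}=\lambda\xi_v-\xi_v'=\frac{c(1-\alpha)}\sigma(\xi_v-\sigma\xi_u).
\]
So $B_1>0$ by Lemma \ref{separatrix}. By \eqref{add}, there are $T_c\in\mathbb R$ and $b>0$, continuous in $c$ near $c_*$, such that with $T=T_c-\lambda t$,
\begin{equation}\label{xi}
\xi_v(t;0)=\kappa b\,\e^{-T}S(T),\qquad\xi_u(t;0)=\frac{(\lambda-\eta-c)\xi_v(t;0)-\lambda\kappa b\,\e^{-T}S'(T)}{c(1-\alpha)} .
\end{equation}
The second formula follows from the first by the second row of $M$.

\emph{The equation $v=0$.} The second coordinate of $Z$ is $-\kappa h+\xi_v(t;h)+O(|h|^2+|\xi|^2)$. Let $\Re T>T_*$, with $T_*$ large. By Rouch\'e's theorem, this coordinate has exactly one zero $h(T)$ in a fixed small disc around $0$. This zero is holomorphic in $T$, real for real $T$, and $O(\e^{-\frac34\Re T})$.

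Cauchy's estimate in $h$ gives $\xi(t;h(T))=\xi(t;0)+O(\e^{-\frac32\Re T})$. The first part of \eqref{hJ} follows from \eqref{xi}. Substituting \eqref{xi} into \eqref{Glin} gives $\G(t;h(T))=1+jh(T)+J(T)$, with $J$ as in \eqref{hJ} and
\[
A_c=\frac{2\lambda^2q^2}{(1-\alpha)(\det M)^2}.
\]
At $c_*$ we have $\det M=\lambda^2$, so $A_{c_*}=A$. The estimates hold for $|\Im T|<5$, and can therefore be differentiated in a smaller half-strip.

\emph{Identification with $G$.} For $0<T<1/|\omega|$ we have $S\ge T/2$ and $|S'|\le2$. If $T_*$ is large, $h(T)$ is thus positive and strictly decreasing on $(T_*,1/|\omega|)$. By Lemma \ref{separatrix} and continuity, there is $\ep>0$ such that, for $0<h<\ep$ and $c$ near $c_*$, the second coordinate of $Z(t;h)$ is positive whenever $T\le T_*$.

Choose $T_1>T_*$ so that $|h(T)|<\ep$ on $\Sigma$. For real $T\in(T_1,1/|\omega|)$, the corresponding time $t$ is then the largest zero of the second coordinate of $Z(\cdot;h(T))$. Now \eqref{GJ} follows from \eqref{shift} and \eqref{Gint}.
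\end{proof}

Let $T_2>\max(T_1,4)$, and restrict $c$ so that $|\omega|<1/T_2$. Put $f(x)=b\,\e^{-x}S(x)$ and
\[
I=[T_2,\infty)\quad\text{if }c\le c_*,\qquad I=[T_2,\pi/\omega-T_2]\quad\text{if }c>c_* .
\]
On $I$ we have $S\ge T_2/2$ and $|S'/S|\le1/S+|\omega|\le3/T_2$. Let $x\in I$ and $|y|\le\pi$. By \eqref{add} and \eqref{hJ},
\begin{equation}\label{circle}
h(x+iy)\ \text{ and }\ {-h'}(x+iy)\quad\text{are both equal to}\quad f(x)\e^{-iy}(1+O(1/T_2)).
\end{equation}
We fix $T_2$ so large that the relative error here is below $1/10$ and $(\log f)'\le-1/2$ on $I$. In particular,
\begin{equation}\label{rays}
\Re h(x\pm\tfrac{3\pi i}4)\le-\tfrac12f(x),\qquad x\in I .
\end{equation}

\begin{lemma}\label{contour}
For any path in $\Sigma$ from $T_2+3\pi i/4$ to $T_2-3\pi i/4$,
\[
\rho_k=-\frac1{2\pi ik}\int\e^{kh(T)}J'(T)\dd T+O(\e^{-\ep k}).
\]
\end{lemma}

\begin{proof}
The integrand is holomorphic in $\Sigma$, so it suffices to treat the vertical segment. By \eqref{circle}, its image under $h$ is close to a circular arc of radius $f(T_2)$, run anticlockwise. For small $\ep$ this arc crosses the line $\Re h=-\ep$ exactly twice. Wherever $\Re h\le0$ on it, we have $|\Im h|\ge f(T_2)/2$.

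By Corollary \ref{regular}, we may choose $\ep$ independently of $c$ so that $G(\e^{-h})$ is holomorphic and bounded on
\[
\{\Re h>0\}\cup\{\Re h\ge-\ep,\ f(T_2)/4\le|\Im h|\le\pi\}.
\]
By analytic continuation, \eqref{GJ} holds on the part of the arc between the two crossings.

In Cauchy's formula $\rho_k=\frac1{2\pi i}\int G(\e^{-h})\e^{kh}\dd h$, integrate vertically from $-\ep-i\pi$ to the first crossing, then along the arc, then vertically to $-\ep+i\pi$. The vertical pieces contribute $O(\e^{-\ep k})$. Adding the two remaining ends of the arc, with integrand $(1+jh+J)\e^{kh}$, costs the same. The integral of $(1+jh)\e^{kh}$ consists of boundary terms, which are $O(\e^{-\ep k})$ by \eqref{rays}. Integrating the term containing $J$ by parts gives the formula.
\end{proof}

\subsection{Below the cutoff}

\begin{proposition}\label{below}
Let $c\to c_*$ and $k\to\infty$. Suppose that $T_0\in I$ satisfies $f(T_0)=1/k$ and $S_0=S(T_0)\to\infty$. Then $\rho_k\sim A/(kS_0)^2$.
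\end{proposition}

\begin{proof}
Since $S_0\le T_0\e^{|\omega|T_0}$, we have $T_0\to\infty$ and $S_0=k^{o(1)}$. Moreover,
\[
kS_0^2\e^{-3T_0/2}=S_0\e^{-T_0/2}/b\to0 .
\]
Let $r=S'(T_0)/S_0$, which tends to $0$. In Lemma \ref{contour} we may replace $J$ by $J_0=J-A_crh$, since this only changes boundary terms. By \eqref{add} and \eqref{hJ},
\begin{align*}
kh(T_0+w)&=\e^{-w}\big(S'(w)+rS(w)\big)+o(1)\,\e^{-\frac32\Re w},\\
kS_0^2J_0(T_0+w)&=-A_c\e^{-w}S(w)+o(1)\,\e^{-\frac32\Re w}.
\end{align*}
These estimates may be differentiated. The two functions converge locally uniformly to $\e^{-w}$ and $-Aw\e^{-w}$.

Use the path that runs horizontally to $T_0+3\pi i/4$, vertically to $T_0-3\pi i/4$, and horizontally back. On the horizontal parts, \eqref{rays} and the bound on $(\log f)'$ give
\[
|\e^{kh}|\le\exp\big(-\tfrac12\e^{|\Re w|/2}\big),\qquad\text{while}\qquad kS_0^2J_0'=O(\e^{2|\Re w|}).
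\]
So dominated convergence applies. With $z=\e^{-w}$, the limiting path is a Hankel contour around the negative axis, and
\[
k^2S_0^2\rho_k\to-\frac A{2\pi i}\int\e^z(1+\log z)\dd z=\frac A{2\pi i}\int\frac{\e^z}z\dd z=A.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}(ii) and Theorem \ref{th2}(i)]
For $c\le c_*$, the function $f$ decreases to $0$ on $I$. Hence $T_0$ exists for large $k$, and $S_0\ge T_0\to\infty$. If $c=c_*$, then $S_0=T_0\sim\log k$. This proves Theorem \ref{th1}(ii).

If $c<c_*$, write $S_0=\e^{\nu T_0}n$, where $n=(1-\e^{-2\nu T_0})/(2\nu)\asymp\min(T_0,1/\nu)\to\infty$. The equation $f(T_0)=1/k$ gives
\[
T_0-\frac{\log k}{1-\nu}=O(\log n)=o\big(\min(T_0,1/\nu)\big).
\]
Since $0\le S'(T)/S(T)\le\nu+1/T$, it follows that
\[
S_0\sim S\Big(\frac{\log k}{1-\nu}\Big)=\frac{k^{(d-1)/2}(1-k^{1-d})}{2\nu}.
\]
As $2\nu\sim d-1$, this proves Theorem \ref{th2}(i).
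\end{proof}

For $c>c_*$ put $\mu=b\,\e^{-\pi/\omega}$, so that $f(\pi/\omega-w)=\mu\e^wS(w)$. Suppose that $k\mu\to0$. Then $T_0\in I$ exists eventually, and both $T_0$ and $\pi/\omega-T_0$ tend to infinity. Hence $S_0\to\infty$. Since $|S'|\le1$ on the real axis and $T_0-\log k=\log(bS_0)$, we have $S_0\sim S(\log k)$. This is Theorem \ref{th2}(ii), once we know that $\zeta\asymp\mu$. We prove that next.

\subsection{At and beyond the cutoff}

Let $c\downarrow c_*$, and set $\hat h(w)=h(\pi/\omega-w)/\mu$ and $\hat J(w)=J(\pi/\omega-w)/\mu$. By \eqref{hJ},
\begin{equation}\label{lambert}
\hat h(w)\to w\e^w,\qquad\hat J(w)\to-A\e^w,
\end{equation}
locally uniformly in $|\Im w|<4$. So $\hat h$ has a real critical point $w_*\to-1$. Put $\hat\zeta=-\mu\hat h(w_*)$, so that $\hat\zeta\sim\mu/\e$.

\begin{proposition}\label{beyond}
If $c\downarrow c_*$ and $k\mu$ stays away from $0$, then $\rho_k\sim Ak^{-2}\varphi(-1-\log(k\hat\zeta))$.
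\end{proposition}

\begin{proof}
Let $x=k\mu$. Passing to subsequences, we may assume that $x\to x_0\in(0,\infty]$. Lemma \ref{contour} reads
\begin{equation}\label{wint}
k^2\rho_k=-\frac x{2\pi i}\int\e^{x\hat h(w)}\hat J'(w)\dd w+O(\e^{-\ep k}).
\end{equation}
We choose the path as follows. It comes in along $\Im w=-3\pi/4$ until $\Re w=T_2$, and then moves vertically to the curve $\{-y\cot y+iy:|y|<\pi\}$. It follows this curve to $-1$ and continues symmetrically in the upper half-plane. Let $\mathcal C$ be the fixed compact part between the two horizontal pieces.

On the curve, $w\e^w=-(y/\sin y)\e^{-y\cot y}$. On the vertical pieces, $3\pi/4\le|\Im w|<\pi$, and so $\Re(w\e^w)\le-T_2\e^{T_2}/\sqrt2$. Hence $\Re(w\e^w)<-1/\e$ on $\mathcal C\setminus\{-1\}$. On the horizontal pieces, \eqref{rays} and \eqref{hJ} give
\begin{equation}\label{tails}
\Re\hat h\le-\e^{\Re w},\qquad\hat J'=O(\e^{\Re w}).
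\end{equation}

Extend the horizontal pieces to infinity and substitute $z=x\e^w$. Collapsing the resulting contour onto the negative axis, we find
\begin{equation}\label{landau}
\frac x{2\pi i}\int\exp(xw\e^w)\,\e^w\dd w=\frac1{2\pi i}\int\e^{z\log z-z\log x}\dd z=\varphi(-\log x).
\end{equation}
If $x_0<\infty$, then \eqref{lambert}, \eqref{tails} and dominated convergence give $k^2\rho_k\to A\varphi(-\log x_0)$. Since $\e k\hat\zeta\to x_0$, this is the claim.

Let $x_0=\infty$. By \eqref{tails}, the horizontal pieces contribute $O(\e^{-x})$ to \eqref{wint}. Deform $\mathcal C$ near $-1$ so that it passes vertically through $w_*$. By \eqref{lambert}, we have $\Re\hat h\le\hat h(w_*)-\ep$ on $\mathcal C$ outside a small disc around $-1$. In that disc the derivatives of $\hat h$ and $\hat J$ converge uniformly, and $\hat h''(w_*)\to1/\e$, $\hat J'(w_*)\to-A/\e$. Laplace's method gives
\begin{equation}\label{saddle}
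k^2\rho_k\sim A\sqrt{\frac x{2\pi\e}}\,\e^{x\hat h(w_*)}\sim A\sqrt{\frac{k\hat\zeta}{2\pi}}\,\e^{-k\hat\zeta}.
\end{equation}
The term $O(\e^{-\ep k})$ is negligible because $\hat\zeta\to0$. The same method applied to \eqref{landau} gives $\varphi(-\log x)\sim\sqrt{x/(2\pi\e)}\,\e^{-x/\e}$ as $x\to\infty$. Taking $\e k\hat\zeta$ for $x$ completes the proof.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th2}]
We claim that $\hat\zeta=\zeta$ for $c$ close to $c_*$. Otherwise they differ along a sequence $c_n\downarrow c_*$. If $k_n$ grows fast enough, \eqref{saddle} then contradicts Theorem \ref{th1}(iii) at $c_n$. Hence $\zeta\sim\mu/\e\sim B\e^{-\pi/\omega}$, with $B=b(c_*)/\e$. This proves parts (ii) and (iii).

It remains to compute $\theta$. By \eqref{circle}, $h>0$ on $I$. By \eqref{lambert}, $\hat h$ has exactly one zero $w_0$ in $[-1/2,T_2]$, and $w_0\to0$. Thus $h(T)>0$ on $[T_2,\pi/\omega-w_0)$, and \eqref{GJ} extends to this interval by analyticity. Letting $T$ tend to its right endpoint gives
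\[
\theta=1-G(1)=-\mu\hat J(w_0)\sim A\mu\sim\e A\zeta.\qedhere
\]
\end{proof}

\appendix
\section{Appendix: proof of Lemma \ref{stable}}

For $|u|\le2c$, $\Re v\ge0$ and $j\in\{O,Y\}$, formula \eqref{g} gives
\begin{equation}\label{gbounds}
|g_j|+|\partial_ug_j|\le CL(\Re v),\qquad|\partial_vg_j|\le\frac{CL(\Re v)}{1+\alpha\eta\Re v}.
\end{equation}
In particular, $|g_j|\le1/2$ on $\mathcal B$ if $V_*$ is large.

Consider the pairs of continuous functions $(f_O,f_Y)$ on $[0,\infty)$ that are bounded by $1/2$, with the supremum distance. To such a pair associate
\[
u(t)=c\int_t^\infty\e^{t-y}(1-f_O(y))\dd y,\qquad v(t)=\e^{\eta t}V+c\int_0^t\e^{\eta(t-y)}(1-f_Y(y))\dd y .
\]
Let $E(t)=\int_0^t\e^{\eta y}\dd y$. Then $|u|\le3c/2$ and $\Re v(t)>x(t)=V_*+cE(t)/2$. So $(f_O,f_Y)\mapsto(g_O(u,v),g_Y(u,v))$ maps our space to itself. Its fixed points correspond exactly to the solutions of \eqref{sys} that have $v(0)=V$ and stay in $\mathcal B$.

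A change of the pair by $\Delta$ changes $u$ by at most $c\Delta$, and $v(t)$ by at most $cE(t)\Delta\le2x(t)\Delta$. By \eqref{gbounds}, the Lipschitz constant of the map is at most
\[
C\sup_{x\ge V_*}\Big(cL(x)+\frac{2xL(x)}{1+\alpha\eta x}\Big).
\]
This tends to $0$ as $V_*\to\infty$. For large $V_*$ there is thus a unique fixed point, and it is the uniform limit of the iterates of the zero pair. At each $t$ these iterates are holomorphic in $(V,s)$ and continuous in $(V,s,c)$, and so is their limit.

If $V$ and $s$ are positive, the map sends non-negative pairs to positive pairs, because $u\le c$ implies $1-\alpha u\ge q>0$. The fixed point then satisfies $0<f_O\le1/2$, which gives $0<u<c$.\qed

\end{document}
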